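\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\be}{\mathbf{e}_1}

\title{Sharp square function estimates for fractal subsets of the moment curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the square function estimate for $s$-dimensional subsets of the moment curve in $\RR^n$, with dimension understood in the quasi-Assouad sense, holds for $2\le p\le 1+\sum_{i=1}^n i\min\{i,1/s\}$. This range is sharp for every $n\ge 2$ and $0<s\le 1$.
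\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Fix $n\ge2$ and let $\gamma(t)=(t,t^2,\dots,t^n)$. A dyadic interval $I\subset[0,1)$ with left endpoint $t_I$ determines the box
$$\theta_I=\Big\{\gamma(t_I)+\sum_{i=1}^n\lambda_i\gamma^{(i)}(t_I):\ |\lambda_i|\le C_0|I|^i\Big\},$$
where $C_0\ge2$ is a fixed constant. Let $\cJ$ be a family of dyadic intervals of length $\delta$. A dyadic interval is \emph{active} if it contains a member of $\cJ$. We call $\cJ$ \emph{$(s,\Lambda)$-regular} if, for all dyadic $\delta\le\rho\le r\le1$, each dyadic interval of length $r$ contains at most $\Lambda(r/\rho)^s$ active intervals of length $\rho$. For $0<s\le1$ put
$$p_n(s)=1+\sum_{i=1}^n i\,w_i,\qquad w_i=\min\{i,1/s\}.$$

\begin{theorem}[Square function estimate]\label{sq}
Let $2\le p\le p_n(s)$. For each $\eps>0$ there are $\eta>0$ and $C$ with the following property. If $\cJ$ is $(s,\delta^{-\eta})$-regular and the Schwartz functions $f_J$ have Fourier support in $\theta_J$, then
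\begin{equation}\label{sqeq}
\Big\|\sum_{J\in\cJ}f_J\Big\|_{L^p(\RR^n)}\le C\delta^{-\eps}\Big\|\Big(\sum_{J\in\cJ}|f_J|^2\Big)^{1/2}\Big\|_{L^p(\RR^n)}.
\end{equation}
\end{theorem}

The hypothesis holds, for small $\delta$, when $\cJ$ consists of the intervals meeting a fixed set of quasi-Assouad dimension at most $s$. Ahlfors $s$-regular sets are examples.

\begin{theorem}[Sharpness]\label{sharp}
Let $p>p_n(s)$. There is an $\eps>0$ such that, for all $\eta>0$ and $C$, the estimate \eqref{sqeq} fails for some $(s,\delta^{-\eta})$-regular family. If $s\ge1/2$, the families can be chosen $(s,\Lambda)$-regular with $\Lambda=\Lambda(n,s,p)$.
\end{theorem}

For the full parabola, the estimate at $p_2(1)=4$ is due to Fefferman and C\'ordoba \cite{F,C}. Maldague \cite{M} reached $p_3(1)=7$, and Guth and Maldague \cite{GM} reached $p_n(1)=1+n(n+1)/2$ in every dimension. Recently Altaf and Maldague \cite{AM} treated fractal subsets of the parabola. For $1/2\le s\le1$ and bounded $\Lambda$ they proved the estimate at $p_2(s)=2+2/s$. Orponen and Roy \cite{ORoy} had obtained the corresponding Nikodym maximal estimate, and had shown that its numerology breaks down below $s=1/2$. Decoupling for fractal subsets of the parabola is studied in \cite{CDGJLM,DF}.

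For $n\ge3$ we know of no earlier result that goes beyond $p_n(1)$ under a dimension hypothesis with $s>0$. Theorem \ref{sq} gives
$$p_n(s)=2+\frac{n^2+n-2}{2s}\qquad\text{for }\tfrac12\le s\le1 .$$
The formula then changes at each of $s=\frac12,\frac13,\dots,\frac1n$, and for $s\le1/n$ it is the constant $1+n(n+1)(2n+1)/6$. For the twisted cubic the three pieces are $2+5/s$, $6+3/s$ and $15$. We do not claim that the range is sharp when $s<1/2$ and $\Lambda$ is required to stay bounded.

\subsection{Proof strategy}

We prove a stronger, local estimate. It is stated in the coordinates
$$y_i(x,t)=\frac{x\cdot\gamma^{(i)}(t)}{i!},\qquad 1\le i\le n .$$
For fixed $t$ the map $x\mapsto y(x,t)$ preserves volume, $y(x,0)=x$, and
\begin{equation}\label{taylor}
y_i(x,t')=\sum_{k\ge i}\binom ki y_k(x,t)(t'-t)^{k-i}.
\end{equation}
For an active interval $I$, let $\cU_I$ be the tiling of $\RR^n$ by the dyadic boxes in the coordinates $y(\cdot,t_I)$ with side lengths
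$$\delta^{-1}\times\delta^{-1}|I|^{-1}\times\dots\times\delta^{-1}|I|^{1-n}.$$
On such a box all the $|f_J|$ with $J\subset I$ are roughly constant. Write
$$f_I=\sum_{J\subset I}f_J,\qquad f=f_{[0,1)},\qquad G_I=\sum_{J\subset I}(1+|f_J|^2),$$
where $J$ ranges over $\cJ$. The added $1$ only serves to absorb errors.

\begin{theorem}\label{main}
Let $2\le p\le p_n(s)$, $\eps>0$ and $R\ge1$. There are $\eta>0$ and $C$ with the following property. Let $\cJ$ be $(s,\delta^{-\eta})$-regular, let $f_J$ have Fourier support in $\theta_J$ and satisfy $\|f_J\|_\infty\le\delta^{-R}$, and let $X\subset B(0,\delta^{-R})$ be a Borel set. Then
\begin{equation}\label{maineq}
\int_X|f|^p\le C\delta^{-\eps}\sum_{I\ \mathrm{active}}\ \sum_{U\in\cU_I,\ U\cap X\ne\emptyset}|U|\,\sup_U G_I^{p/2}.
\end{equation}
\end{theorem}

Only boxes that meet $X$ occur on the right. We use this feature in the proof of Theorem \ref{sharp} as well.

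Consider the quantities
$$\sum_{|I|=\delta^v}\int\Big(\sum_{I'\subset I,\ |I'|=\delta^u}|f_{I'}|^2\Big)^{p/2},\qquad 0\le v\le u\le1 .$$
We start at $(v,u)=(0,0)$ and want to arrive at $u=1$. Local orthogonality can increase $u$, and incidence geometry can increase $v$. This way of organizing a square function estimate, with a family of boxes attached to each intermediate arc, is due to Guth, Wang and Zhang \cite{GWZ} and was developed further in \cite{GM}.

We replace these quantities by entropies of a random point $x\in X$ and a random parameter $t$. As $\delta\to0$, the entropies converge to a Lipschitz function of the logarithms of the side lengths of a box. Submodularity forces this function to have a linear blow-up at almost every box that matters, although these boxes form only a two-dimensional part of the boundary of its domain. Each consecutive pair of coordinates $(y_i,y_{i+1})$ then gives a planar incidence problem, to which we apply the Furstenberg set estimate of Ren and Wang \cite{RW}. That estimate is the only deep result we use. Limits and blow-ups of multi-parameter branching functions were used in incidence geometry by Cohen, Pohoata and Zakharov \cite{CPZ}.

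Implicit constants may depend on $n,s,p,C_0$ and $R$. We write $q=p/2$.

\section{Proof of the square function estimate from Theorem \ref{main}}

By Taylor's formula, if $I'\subset I$ are active, then
\begin{equation}\label{supp}
\operatorname{supp}\widehat{f_{I'}}-\gamma(t_{I'})\subset\Big\{\sum_i\lambda_i\gamma^{(i)}(t_I):\ |\lambda_i|\lesssim|I'|\,|I|^{i-1}\Big\}.
\end{equation}

Fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]^n$ and with $\hat\psi$ supported in a small ball about the origin. For each lattice cube $Q$ of side $\delta^{-n}$, let $\psi_Q$ be the copy of $\psi$ adapted to $Q$. Then $\sum_Q|\psi_Q|^p\lesssim1$, and multiplying $f_J$ by $\psi_Q$ only enlarges $C_0$. So, with $Sf=(\sum_J|f_J|^2)^{1/2}$, it is enough to bound $\int_Q|f|^p$ by $C\delta^{-\eps}\|Sf\|_p^p$ for $Q=[0,\delta^{-n}]^n$.

Normalize $\|Sf\|_p=\delta^{-n^2}$. Bernstein's inequality gives $\|f_J\|_\infty\lesssim\delta^{-n^2}$, so Theorem \ref{main} applies with $X=Q$ and $R=n^2+1$ when $\delta$ is small. The constant terms in the $G_I$ contribute $O(\delta^{-1-n^2-q})$ to the double sum, which is $O(\|Sf\|_p^p)$. By \eqref{supp}, the function $\sum_{J\subset I}|f_J|^2$ has Fourier support in a bounded dilate of the box dual to those in $\cU_I$. The Plancherel--P\'olya inequality therefore gives, for each dyadic $r$,
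$$\sum_{|I|=r}\sum_{U\in\cU_I}|U|\sup_U\Big(\sum_{J\subset I}|f_J|^2\Big)^q\lesssim\sum_{|I|=r}\int\Big(\sum_{J\subset I}|f_J|^2\Big)^q\le\|Sf\|_p^p .$$
There are $O(\log(1/\delta))$ values of $r$, and Theorem \ref{sq} follows.

\section{Outline of the proof of the main theorem}\label{secoutline}

For $\delta$ bounded below, \eqref{maineq} follows from Cauchy--Schwarz. So if Theorem \ref{main} is false, there is a sequence $\delta\to0$ of examples with $(s,\delta^{-o(1)})$-regular families in which $\int_X|f|^p$ exceeds $\delta^{-\eps}$ times the double sum in \eqref{maineq}. Let $\cT=\{(v,u):0\le v\le u\le1\}$. Sections \ref{secorth}--\ref{secfurst} extract the following objects from such a sequence.

\begin{prop}\label{limit}
There are a Lipschitz function $\phi$ on $\cT$, a bounded Borel function $g$ on $\cT$ which is $1$-Lipschitz in $v$, and a nondecreasing $1$-Lipschitz function $\beta$ on $[0,1]$, with these properties.
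\begin{enumerate}
\item[(a)] For $v\le v'\le u\le u'$,
\begin{gather*}
g(v,u)-g(v',u)\ge\beta(v')-\beta(v),\\
g(v,u)-g(v,u')\le g(v',u)-g(v',u')\le\beta(u')-\beta(u).
\end{gather*}
\item[(b)] The function $\Psi=\phi+qg$ satisfies $\Psi(v,1)\le\Psi(0,0)-\eps$ for every $v$.
\item[(c)] Put
$$\tau=-\partial_vg,\qquad\kappa(v,u)=\max\Big\{0,\ \limsup_{h\downarrow0}\frac{g(v,u)-g(v,u+h)}h\Big\},$$
and $m_i(\kappa,\tau)=\min\{1,\kappa+(i-1)\tau\}$. Almost everywhere in $\cT$ we have $0\le\tau\le s$, $\partial_u\phi\ge0$ and $\partial_v\phi\ge\tau$. Almost everywhere on the set where $\kappa>0$ and $\tau>0$,
$$\partial_u\phi\ge\sum_{i=1}^nm_i(\kappa,\tau),\qquad\partial_v\phi\ge\tau+\sum_{i=1}^n(i-1)m_i(\kappa,\tau).$$
\end{enumerate}
\end{prop}

Roughly, $\delta^{-g}$ is the size of the inner sum in the quantities of Section 1.2, and $\delta^{-\phi}$ is the total volume on which it has that size. The next proposition contradicts (b), and so completes the proof of Theorem \ref{main}. It is the only step that uses the upper bound on $p$.

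\begin{prop}\label{path}
If $2\le p\le p_n(s)$, then \textup{(a)} and \textup{(c)} imply $\max_v\Psi(v,1)\ge\Psi(0,0)$.
\end{prop}

\begin{proof}
Where $\kappa,\tau>0$, the rates of change of $\Psi$ in $u$ and in $v$ are at least
$$A(\kappa,\tau)=\sum_im_i-q\kappa\qquad\text{and}\qquad B(\kappa,\tau)=\sum_i(i-1)m_i-(q-1)\tau$$
respectively. The hypothesis on $p$ reads $q-1\le\frac12\sum_{i\ge2}iw_i$. Let $0<\tau\le s$. Then $m_i(\tau,\tau)\ge\tau w_i$ for all $i$, and $m_i(0,\tau)\ge\tau w_i/2$ for $i\ge2$. Consequently
$$(A+B)(0,\tau)\ge0,\qquad(A+B)(\tau,\tau)\ge0,\qquad B(\tau,\tau)\ge0,$$
where the last inequality uses $i-1\ge i/2$ for $i\ge2$. The $m_i$ are concave and nondecreasing, so
\begin{equation}\label{AB}
(A+B)(\kappa,\tau)\ge-q(\kappa-\tau)_+\qquad(\kappa\ge0,\ 0<\tau\le s).
\end{equation}
Suppose that $\kappa_1\ge0$, $0<\tau_1\le s$ and $B(\kappa_1,\tau_1)<0$. Then $\kappa_1<\tau_1$, and hence $A(\kappa_1,\tau_1)>0$. Since $A(0,\tau_1)\ge0$, concavity and monotonicity give
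\begin{equation}\label{BA}
B(\kappa_1,\tau_1)<0\quad\Longrightarrow\quad A(\kappa,\tau)\ge-q(\kappa-\kappa_1)_+\quad\text{for all }\kappa\ge0,\ \tau\ge\tau_1 .
\end{equation}

By (a), $\kappa$ is nondecreasing in $v$ and $\tau$ is nondecreasing in $u$. Also $\kappa(v,u)\le\beta'(u)$ and $\tau(v,u)\ge\beta'(v)$ wherever the derivatives exist. Since $g(v,u)+u$ is nondecreasing in $u$,
\begin{equation}\label{gint}
g(v,u')-g(v,u)\ge-\int_u^{u'}\kappa(v,w)\,dw .
\end{equation}

Let $\Phi(u)=\max_{v\le u}\Psi(v,u)$. The function $\Phi(u)+qu$ is nondecreasing, so it suffices to prove $\Phi'\ge0$ almost everywhere. Put $\kappa_*(u)=\sup_{v<u}\kappa(v,u)$. Almost every $u_0\in(0,1)$ has the following properties: $\Phi'(u_0)$ exists; (c) holds at $(v,u_0)$ for almost every $v$; and $u_0$ is a Lebesgue point of $\kappa_*$ and of $\kappa(v,\cdot)$ for every rational $v<u_0$. Fix such a point, and let $v_0$ be the largest $v$ with $\Psi(v,u_0)=\Phi(u_0)$.

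\smallskip
\emph{Case 1: $v_0<u_0$.} Let $\kappa_0=\lim_{v\downarrow v_0}\kappa(v,u_0)$. Given $\zeta>0$, choose a rational $v_1\in(v_0,u_0)$ with $\kappa(v_1,u_0)\le\kappa_0+\zeta$. By monotonicity in $v$,
\begin{equation}\label{leb}
\sup_{v\le v_1}\int_{u_0}^{u_0+h}(\kappa(v,u)-\kappa_0)_+\,du\le\zeta h+o(h).
\end{equation}
We claim that $\Psi(v_0,u_0+h)\ge\Psi(v_0,u_0)-q\zeta h-o(h)$. Since $\zeta$ is arbitrary, this gives $\Phi'(u_0)\ge0$.

If $\kappa_0=0$, the claim follows from \eqref{gint} and \eqref{leb}, because $\phi$ is nondecreasing in $u$. Suppose $\kappa_0>0$. As $v_0$ is the largest maximizer, $\partial_v\Psi(\cdot,u_0)<0$ on a set of positive measure in every right neighborhood of $v_0$. Choose $v\in(v_0,v_1)$ in this set such that (c) holds at $(v,u_0)$ and at $(v,u)$ for almost every $u$. Then $\tau(v,u_0)>0$ and $B(\kappa(v,u_0),\tau(v,u_0))<0$. We have $\kappa(v,u_0)\ge\kappa_0$, and $\tau(v,u)\ge\tau(v,u_0)$ for $u\ge u_0$. So \eqref{BA} gives
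$$\partial_u\phi-q\kappa\ge-q(\kappa-\kappa_0)_+$$
at $(v,u)$ for almost every $u\ge u_0$; this is trivial where $\kappa=0$. Integrate using \eqref{gint} and \eqref{leb}, and let $v\downarrow v_0$. The claim follows.

\smallskip
\emph{Case 2: $v_0=u_0$.} If $\kappa_*(u_0)=0$, then \eqref{gint} gives $\Psi(u_0,u_0+h)\ge\Psi(u_0,u_0)-o(h)$, and we are done. If $\kappa_*(u_0)>0$, we move along the diagonal. For small $r>0$ let
$$\Pi=\{(v,u):u_0\le u\le u_0+h,\ u-r\le v\le u\}.$$
Integrate over $\Pi$ along each of the two coordinate directions and add the results. The terms on the slanted sides cancel, leaving
$$\int_0^r\big[\Psi(u_0+h-w,u_0+h)-\Psi(u_0-w,u_0)\big]\,dw\ge\iint_\Pi(\partial_u\phi+\partial_v\phi-q\kappa-q\tau).$$
By (c) and \eqref{AB}, the integrand on the right is almost everywhere at least
$$-q|\beta'(u)-\beta'(v)|-q\mathbf 1_{\{\kappa=0\}}.$$
Divide by $r$ and let $r\to0$. The first term disappears because translation is continuous in $L^1$. For the second we use $\kappa(u-r,u)\uparrow\kappa_*(u)$. We obtain
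$$\Psi(u_0+h,u_0+h)-\Psi(u_0,u_0)\ge-q\,\big|\{u\in[u_0,u_0+h]:\kappa_*(u)=0\}\big|=-o(h).$$
Again $\Phi'(u_0)\ge0$.
\end{proof}

We close this section with the notation for the proof of Proposition \ref{limit}. Write $\delta=2^{-\ell}$, $N=\lfloor\log\ell\rfloor$ and $K=\delta^{-1/N}$. An active interval has \emph{level} $m$, for $0\le m\le N$, if its length is $2^{-\lfloor m\ell/N\rfloor}$. Its \emph{children} are its active subintervals of level $m+1$. There are $O(K)$ of them.

Let $t$ be the left endpoint of a member of $\cJ$. For $v\ge0$, let $t_v$ be the left endpoint of the dyadic interval of length $2^{-\lfloor v\ell\rfloor}$ containing $t$. For $a\in\RR^n$ define the following function of $(x,t)$:
$$Z(v,a)=\Big(t_v,\ \big(\lfloor2^{-\lfloor a_i\ell\rfloor}y_i(x,t_v)\rfloor\big)_{1\le i\le n}\Big).$$
It records $t_v$ and the \emph{cell} containing $x$, which is a box with sides $\sim\delta^{-a_i}$. Put
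$$a(v,u)=(u,u+v,\dots,u+(n-1)v),\qquad P(v,u)=(v,a(v,u)),\qquad P_{j,m}=P(j/N,m/N).$$
For an interval $I$ of level $j$, the cells of $Z(P_{j,N})$ are comparable to the boxes in $\cU_I$. We write $\be$ for the unit vector in the $a_1$ direction.

\section{Local orthogonality}\label{secorth}

The functions $|f_J|$ are only roughly constant on boxes, and they may vanish on $X$. The next lemma lets us work with their actual values. Its second part is an outlier removal argument, in the spirit of Dunagan and Vempala \cite{DV}.

\begin{lemma}\label{matrix}
Let $M\ge2$ and $m\le M$. Let $\sA_1,\dots,\sA_m$ be Hermitian $D\times D$ matrices with eigenvalues in $[M^{-1},M]$. For a set $\cS$ of indices and $k\in\cS$, put $\sA_\cS=\sum_{j\in\cS}\sA_j$ and $\lambda_k^\cS=\operatorname{tr}(\sA_\cS^{-1}\sA_k)$. Then
$$\sA_k\le\lambda_k^\cS\sA_\cS,\qquad\sum_{k\in\cS}\lambda_k^\cS=D.$$
Moreover, the indices can be partitioned into at most $1+\log_2m$ classes $\cS$, each of which satisfies $\lambda_k^\cS\le8D\log M/|\cS|$ for all $k\in\cS$.
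\end{lemma}

\begin{proof}
The norm of the positive matrix $\sA_\cS^{-1/2}\sA_k\sA_\cS^{-1/2}$ is at most its trace, and these matrices sum to the identity. This proves the first part.

For the second, start with all $m$ indices. As long as the current set $\cS$ contains a $k$ with $\lambda_k^\cS>8D\log M/m$, delete it. If $m\le2$, nothing is deleted. Otherwise each deletion multiplies $\det\sA_\cS$ by at most $\exp(-\lambda_k^\cS)$, so $\lceil m/2\rceil$ deletions would multiply it by at most $M^{-4D}$. This is impossible, since $M^{-D}\le\det\sA_\cS\le M^{2D}$ for nonempty $\cS$. Thus more than half of the indices survive. They form the first class, and we repeat the procedure with the rest.
\end{proof}

The matrices arise as follows. Suppose that $h$ has Fourier support in a ball of radius $O(1)$ about the origin and $\|h\|_\infty\le\delta^{-O(1)}$. Let $V(z)\in\RR^D$ list the monomials of degree at most $C\ell$, so that $D=\ell^{O(1)}$. For $C$ large, Bernstein's inequality and Taylor's theorem give a vector $c$ with $|c|\le\delta^{-O(1)}$ and $|h-V^Tc|\le\delta$ on $[0,1]^n$. Let $\mathsf P$ be the projection onto the coordinate of the constant monomial. Since $|V|^2\le D$ on $[0,1]^n$,
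\begin{equation}\label{model}
1+|h|^2\sim V^T\sA V\quad\text{on }[0,1]^n,\qquad\text{where }\sA=cc^*+\mathsf P+D^{-1}\mathrm{Id}.
\end{equation}
The eigenvalues of $\sA$ lie between $\delta^{O(1)}$ and $\delta^{-O(1)}$.

\begin{lemma}\label{share}
Let $I$ have level $j<N$ and let $U\in\cU_I$. There are numbers $\lambda_{I'}>0$, indexed by the children of $I$, such that $\sum_{I'}\lambda_{I'}\le\ell^{O(1)}$ and $G_{I'}\le\lambda_{I'}G_I$ on $U$.
\end{lemma}

\begin{proof}
Rescale $U$ to the unit cube. By \eqref{supp}, a modulation of each $f_J$ with $J\subset I$ satisfies \eqref{model} with some matrix $\sA_J$. Apply the first part of Lemma \ref{matrix} to the matrices $\sum_{J\subset I'}\sA_J$.
\end{proof}

The next lemma combines the triangle inequality with orthogonality in the $y_1$ direction. For a fixed interval of level $m$, we call the cells of $Z(P_{m,m})$ \emph{small cells} and those of $Z(P_{m,m}+\be/N)$ \emph{columns}.

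\begin{lemma}\label{step}
Let $I$ have level $m<N$. There are probability distributions $\pi_x$ on the children of $I$, measurable in $x$, and a function $W_I\ge1$ on $\RR^n$, with the following properties. The function $W_I$ is constant on small cells, and its values on the small cells of any column sum to at most $\ell^{O(1)}K$. Whenever $\pi_x(I')>0$,
$$\frac{1+|f_I(x)|^2}{1+|f_{I'}(x)|^2}\le\frac{\ell^{O(1)}}{\pi_x(I')}\min\Big\{\frac1{\pi_x(I')},\,W_I(x)\Big\}.$$
\end{lemma}

\begin{proof}
Use the coordinates $z_i=|I|^iy_i(x,t_I)$. Small cells then have sides $\sim1$, and columns have length $\sim K$ in the $z_1$ direction. The cells of $Z(P_{m,m+1})$ are unions of columns and have all sides $\sim K$. We work in one of these large cells.

Apart from a unimodular factor common to all children, $f_{I'}=e^{2\pi i\xi_{I'}\cdot z}h_{I'}$, where $\xi_{I'}=\gamma((t_{I'}-t_I)/|I|)$. By \eqref{supp}, $h_{I'}$ has Fourier support in a ball of radius $O(1/K)$ about the origin. Rescaling the large cell to the unit cube, we get vectors $c_{I'}$ and matrices $\sA_{I'}$ as in \eqref{model}. Split the children into $O(\ell)$ classes by Lemma \ref{matrix}, and for each class put
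$$E_\cS(z)=\sum_{I'\in\cS}e^{2\pi i\xi_{I'}\cdot z}\,\sA_\cS^{-1/2}c_{I'} .$$
The coefficients satisfy $\sum_{I'\in\cS}|\sA_\cS^{-1/2}c_{I'}|^2\le D$. In particular $|E_\cS|^2\le D|\cS|$. By Cauchy--Schwarz,
$$1+\Big|\sum_{I'\in\cS}f_{I'}\Big|^2\lesssim(1+|E_\cS|^2)\,V^T\sA_\cS V\sim(1+|E_\cS|^2)\sum_{I'\in\cS}(1+|f_{I'}|^2).$$

Given $x$, take the first class $\cS$ that maximizes $|\sum_{I'\in\cS}f_{I'}(x)|$. Let $\pi_x$ be supported on $\cS$ and proportional to $1+|f_{I'}(x)|^2$ there. Then the ratio in the lemma is at most $\ell^{O(1)}(1+|E_\cS|^2)/\pi_x(I')$. Also $\pi_x(I')\lesssim\lambda_{I'}^\cS\le\ell^{O(1)}/|\cS|$, so that $1+|E_\cS|^2\le\ell^{O(1)}/\pi_x(I')$.

Finally, on each small cell let $W_I$ be the supremum of $1+\sum_\cS|E_\cS|^2$. The frequencies $\xi_{I'}$ are bounded, and their first coordinates are $\gtrsim1/K$-separated. So $E_\cS$ and its derivatives up to order $n$ have squared $L^2$ norm $O(KD)$ on a column. The Sobolev inequality on each small cell gives the required bound for $W_I$.
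\end{proof}

\section{The entropy function}\label{secent}

In this section we construct $\phi,g,\beta$ and prove parts (a) and (b) of Proposition \ref{limit}. We write $\lg$ for the logarithm to base $1/\delta$, and measure Shannon entropy $\HH$ in the same base. An error is \emph{negligible} if it is at most $N^{O(1)}/\ell$. Thus $\lg\ell$ is negligible, as is a sum of $N^{O(1)}$ negligible errors. The symbol $\preceq$ denotes an inequality up to a negligible error. We will use Gibbs' inequality: for discrete random variables $Y,Y'$ and a positive weight $w$,
\begin{equation}\label{gibbs}
\HH(Y\mid Y')+\EE\lg w(Y,Y')\le\lg\sup_{y'}\sum_yw(y,y'),
\end{equation}
where the sum is over the values $y$ that occur together with $y'$.

\subsection{A random point and a random interval}

Choose $x\in X$ with density proportional to $(1+|f|^2)^q$. Set $I_0=[0,1)$, and choose $I_{m+1}$ among the children of $I_m$ according to the distribution $\pi_x$ of Lemma \ref{step}. Let $t=t_{I_N}$.

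We make this distribution uniform by conditioning. Consider the $N^{O(1)}$ points $P=(v,a)$ with $v\ge0$ whose coordinates lie in $N^{-1}\mathbb Z\cap[-N,N]$. Each $Z(P)$ takes at most $\delta^{-O(N)}$ values. So, with probability at least $1/2$, all the observed values have probability at least $\delta^{O(N)}$. Pigeonhole the dyadic sizes of all these probabilities at once. This gives an event $\Omega$, with $\lg(1/\mathbb P(\Omega))$ negligible, on which each of them is constant up to a factor $2$. \emph{From now on we condition on $\Omega$.}

Let $\cD=\{(v,a):v\ge0,\ a_{i+1}-a_i\le v\text{ for }1\le i<n\}$. Formula \eqref{taylor} has the following consequence.
\begin{equation}\label{frame}
\begin{gathered}
\text{If }(v,a)\in\cD\text{ and }v'\ge v,\text{ then }Z(v',a)\text{ and }(t_{v'},Z(v,a))\\
\text{determine each other up to }O(1)\text{ possibilities.}
\end{gathered}
\end{equation}
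For fixed $v$, the cells are nested as $a$ increases. Hence $H_\delta(P)=\HH(Z(P))$ is uniformly Lipschitz on $\cD$, up to errors $O(1/\ell)$. Moreover, locally uniformly for $P\in\cD$,
\begin{equation}\label{unif}
Z(P)\text{ takes at most }\delta^{-H_\delta(P)-o(1)}\text{ values, each with probability at most }\delta^{H_\delta(P)-o(1)}.
\end{equation}
At grid points this is immediate from the choice of $\Omega$. Any other point can be compared with a finer and a coarser grid point of $\cD$ at distance $O(1/N)$.

Put $F_\delta(v,a)=H_\delta(v,a)+\sum_ia_i$. After passing to a subsequence, $F_\delta$ converges locally uniformly on $\cD$ to a Lipschitz function $F$. We define
$$\phi(v,u)=F(P(v,u)).$$
By \eqref{frame}, $F_\delta(v',a)-F_\delta(v,a)=\HH(t_{v'}\mid Z(v,a))+O(1/\ell)$. Likewise, the increment of $F_\delta$ when $a_i$ grows by $h$ is $h$ minus the entropy of the finer $i$th coordinate given the coarser cell. Conditioning reduces entropy, and $\cJ$ is $(s,\delta^{-o(1)})$-regular. Therefore, in the sense of distributions,
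\begin{equation}\label{submod}
0\le\partial_vF\le s,\qquad0\le\partial_iF\le1,\qquad\partial_v\partial_iF\ge0,\qquad\partial_i\partial_jF\le0\quad(i\ne j),
\end{equation}
where $\partial_i=\partial/\partial a_i$. The finite difference forms of the last two inequalities hold for $F_\delta$ with negligible errors.

\subsection{The function $g$}

For $0\le j\le m\le N$, and whenever the indices make sense, define
\begin{align*}
\alpha_m&=\EE\lg(1+|f_{I_m}(x)|^2),&\beta_m&=\HH(I_{m+1}\mid I_m,x),\\
\sigma_{j,m}&=\HH(I_{j+1}\mid Z(P_{j,m})),&d_{j,m}&=F_\delta(P_{j,m}+\be/N)-F_\delta(P_{j,m}).
\end{align*}
Note that $0\le\beta_j\le\sigma_{j,m}\preceq1/N$.

The difference $\EE\lg(1/\pi_x(I_{m+1}))-\beta_m$ is one of the nonnegative terms in the chain rule for the relative entropy of the conditioned law with respect to the original law. It is therefore at most $\lg(1/\mathbb P(\Omega))$. Applying \eqref{gibbs} to the small cell given the column, we find $\EE\lg W_{I_m}(x)\preceq d_{m,m}$. So Lemma \ref{step} gives
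\begin{equation}\label{onestep}
\alpha_m-\alpha_{m+1}-\beta_m\preceq\min\{\beta_m,d_{m,m}\}.
\end{equation}

Now set
$$g_{j,m}=\alpha_m+\sum_{j\le i<m}\sigma_{i,m},\qquad\kappa_{j,m}=g_{j,m}-g_{j,m+1}.$$
For $j<m<N$ we claim that
\begin{equation}\label{mono}
\kappa_{j+1,m}-\kappa_{j,m}=\sigma_{j,m+1}-\sigma_{j,m}\succeq\max\{0,\ d_{j+1,m}-d_{j,m}\}.
\end{equation}
The equality is immediate, and $\sigma_{j,m}$ is nondecreasing in $m$. For the remaining inequality write $v=j/N$, $v'=(j+1)/N$, $a=a(v,m/N)$ and $a^+=a+\be/N$. The vector $a(v',m/N)$ has the same first coordinate as $a$, and its other coordinates are larger. Hence $d_{j+1,m}\preceq F_\delta(v',a^+)-F_\delta(v',a)$, and
$$d_{j+1,m}-d_{j,m}\preceq\HH(I_{j+1}\mid Z(v,a^+))-\HH(I_{j+1}\mid Z(v,a))\le\sigma_{j,m+1}-\sigma_{j,m}.$$
This proves \eqref{mono}. Since $\kappa_{m,m}\le\alpha_m-\alpha_{m+1}-\beta_m$, we deduce from \eqref{onestep} and \eqref{mono} that
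\begin{equation}\label{kappa}
\kappa_{j,m}\preceq\min\{\beta_m,d_{j,m}\}\qquad(j\le m<N).
\end{equation}

The functions $g_\delta(v,u)=g_{\lfloor vN\rfloor,\lfloor uN\rfloor}$ are uniformly bounded. Up to $o(1)$, they are $1$-Lipschitz in $v$, and $g_\delta+u$ is nondecreasing in $u$. Apply Helly's selection theorem for each rational $v$. Along a subsequence, $g_\delta$ then converges at every point of $\cT$ to a function $g$. We may also assume that $\sum_{m<\lfloor uN\rfloor}\beta_m$ converges to a function $\beta(u)$. Part (a) follows from $\sigma_{j,m}\ge\beta_j$, \eqref{mono} and \eqref{kappa}.

For part (c) we will need two more inequalities. If $0<v<u<1$ and $h>0$ is small, then
\begin{align}
g(v,u)-g(v+h,u)&\le F(v+h,a(v,u+nh))-F(v,a(v,u+nh)),\label{gv}\\
g(v,u)-g(v,u+h)&\le F(P(v,u)+h\be)-F(P(v,u)).\label{gu}
\end{align}
The left side of \eqref{gv} is a limit of sums of terms $\sigma_{i,m}$. Enlarging the cell in each term to have exponents $a(v,u+nh)$ can only increase it, and the resulting sum telescopes by \eqref{frame}. By \eqref{kappa}, the left side of \eqref{gu} is bounded in the limit by sums of terms $d_{j,m}$. Decreasing $a_2,\dots,a_n$ in each term to their values in the first term can only increase it, and again the sum telescopes.

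\subsection{Proof of part (b)}

The relative entropy of the law of $x$ with respect to its original law is negligible. Also, the differential entropy of $x$ is at most the entropy of the unit cube containing it, which is $F_\delta(P_{0,0})$. Together these facts give
$$\lg\int_X(1+|f|^2)^q\preceq F_\delta(P_{0,0})+qg_{0,0}.$$

Let $U_j\in\cU_{I_j}$ be the box containing $x$. The pair $(I_j,U_j)$ and $Z(P_{j,N})$ determine each other up to $O(1)$ possibilities. Lemma \ref{share} and \eqref{gibbs}, with the weights $\lambda_{I'}$, show that
$$\sigma_{j,N}+\EE\lg G_{I_{j+1}}(x)\preceq\EE\lg G_{I_j}(x).$$
As $\EE\lg G_{I_N}(x)=\alpha_N$, it follows that $g_{j,N}\preceq\EE\lg G_{I_j}(x)$. One more application of \eqref{gibbs} gives
$$F_\delta(P_{j,N})+qg_{j,N}\preceq\lg\sum_{I\text{ of level }j}\ \sum_{U\in\cU_I,\ U\cap X\ne\emptyset}|U|\sup_UG_I^q .$$
By the choice of our sequence of examples, $\Psi(v,1)\le\Psi(0,0)-\eps$ for every $v$.

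\section{Linear blow-ups}\label{secblow}

The points $P(v,u)$ lie in a two-dimensional face of $\cD$, so Rademacher's theorem controls $F$ there only in two directions. The signs in \eqref{submod} control the others. Let
$$\cD_0=\{(w,b)\in\RR\times\RR^n:\ b_{i+1}-b_i\le w\text{ for }1\le i<n\}.$$
This is the tangent cone of $\cD$ at $P(v,u)$ when $v>0$.

\begin{lemma}\label{linear}
For almost every $(v,u)\in\cT$ there are $\sigma\in[0,s]$, $d_1,\dots,d_n\in[0,1]$ and a sequence $h\to0$ along which, with $P=P(v,u)$,
$$\frac{F(P+h(w,b))-F(P)}h\longrightarrow\sigma w+\sum_id_ib_i$$
locally uniformly on $\cD_0$.
\end{lemma}

\begin{proof}
The vector fields $T_1=\sum_i\partial_i$ and $T_2=\partial_v+\sum_i(i-1)\partial_i$ are tangent to the plane of the points $P(v,u)$. Expanding the right side shows that
$$\sum_{i<j}(i-j)^2(-\partial_i\partial_jF)+\sum_ii\,\partial_v\partial_iF=T_1\partial_vF+\sum_i\big((i-1)T_2-(i-1)^2T_1\big)\partial_iF .$$
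By \eqref{submod}, every term on the left is nonnegative, while the right side is a sum of tangential derivatives of bounded functions.

Let $\chi\ge0$ be smooth and compactly supported in the interior of $\cT$, and let $z$ be a small vector in the interior of $\cD_0$. Mollify $F$, evaluate the identity at $P(v,u)+z$, and integrate against $\chi$. After integration by parts, each mixed second derivative has $L^1(\chi\,dv\,du)$ norm at most $C_\chi$, uniformly in $z$ and in the mollification.

Let $\rho$ be a closed rectangle in the interior of $\cD_0$ with sides parallel to two coordinate axes. Write $\square_\rho F$ for the alternating sum of $F$ over its four vertices. Integrating the last bound over $z\in h\rho$ and removing the mollification, we get
$$\iint\chi\,|\square_{P(v,u)+h\rho}F|\,dv\,du\le C_{\chi,\rho}h^2 .$$
So for almost every $(v,u)$ we have $h^{-1}\square_{P+h\rho}F\to0$ along $h=2^{-k}$, for all such rectangles with rational vertices. Fix such a point at which $\phi$ is also differentiable.

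By the Arzel\`a--Ascoli theorem, a subsequence of the blow-ups converges to a Lipschitz function $F_0$ on $\cD_0$. All its mixed second derivatives vanish. Since $\cD_0$ is convex,
$$F_0(w,b)=k_0(w)+\sum_ik_i(b_i)$$
with $k_0,\dots,k_n$ Lipschitz on $\RR$. The differentiability of $\phi$ means that $k_0(w)+\sum_ik_i(r+(i-1)w)$ is linear in $(w,r)$. The $n+1$ linear forms that appear here are pairwise nonproportional. Applying the $n$ directional derivatives that annihilate all but one of them, we find $k_i^{(n)}=0$ for every $i$. A Lipschitz polynomial is affine, so $F_0$ is linear. The bounds on its coefficients come from \eqref{submod}.
\end{proof}

\section{An incidence estimate}\label{secfurst}

A nonempty family of dyadic $\Delta$-squares is a \emph{$(\Delta,\nu,C)$-set} if every ball of radius $r\ge\Delta$ meets at most a fraction $Cr^\nu$ of its members. The same definition applies to dyadic $\Delta$-tubes, identified with squares in the slope--intercept plane. We use the discretized Furstenberg set estimate in the following form. Its proof builds on work of Orponen and Shmerkin \cite{OS}.

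\begin{theorem}[Ren--Wang {\cite[Theorem 4.1]{RW}}]\label{rw}
Let $0<\sigma\le1$, $0<\nu\le2$ and $\eps'>0$. There is an $\eta'>0$ such that the following holds for small $\Delta$. Suppose that $\mathcal P$ is a $(\Delta,\nu,\Delta^{-\eta'})$-set of squares in $[0,1]^2$. Suppose that a family $\mathbb T$ of dyadic $\Delta$-tubes contains, for each square of $\mathcal P$, a $(\Delta,\sigma,\Delta^{-\eta'})$-set of tubes meeting that square. Then
$$|\mathbb T|\ge\Delta^{-\min\{\sigma+\nu,\ (3\sigma+\nu)/2,\ \sigma+1\}+\eps'}.$$
\end{theorem}

In \cite{RW} the sets of tubes have a common cardinality $\sim M$, and the bound has a factor $M$ in place of $\Delta^{-\sigma}$. The version above follows by pigeonholing, since $M\gtrsim\Delta^{-\sigma+\eta'}$.

\begin{lemma}\label{chain}
In Lemma \ref{linear}, let $0<v<u<1$ and $i<n$. If $\sigma>0$ and $d_i>0$, then
$$d_{i+1}\ge\min\{1,d_i+\sigma\}.$$
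\end{lemma}

\begin{proof}
Put $\mu_1=1-d_i<1$ and $\mu_2=1-d_{i+1}$. We may assume $\mu_2>0$. For $w,r_1,r_2\in[0,1]$ with $r_1-r_2\le w$, let
$$Z[w;r_1,r_2]=Z\big(P+h(w;\,0,\dots,0,-r_1,-r_2,-1,\dots,-1)\big),$$
where $-r_1$ is in the position of $a_i$. The displayed increment belongs to $\cD_0$. Let $h\to0$ along the sequence of Lemma \ref{linear}, sufficiently slowly as $\delta\to0$, and let $\Delta\sim\delta^h$ be dyadic. Write $Z_0=Z[0;0,0]$, and let $H_0$ be its entropy to base $1/\Delta$. By Lemma \ref{linear} and \eqref{unif}, $Z[w;r_1,r_2]$ takes at most $\Delta^{-H-o(1)}$ values, each with probability at most $\Delta^{H-o(1)}$, where
$$H=H_0+\sigma w+\mu_1r_1+\mu_2r_2 .$$

A value of $Z_0$ confines $(y_i,y_{i+1})(x,t_v)$ to a rectangle. Rescale this rectangle to the unit square, and call the resulting random point $z=(z_1,z_2)$. Let $T=2^{\lfloor v\ell\rfloor}(t_{v+h}-t_v)\in[0,1)$. Given $Z_0$, and up to $O(1)$ possibilities, $Z[0;r,r]$ records the $\Delta^r$-square containing $z$. Similarly, $Z[w;1,1]$ records the $\Delta$-square containing $z$ and the $\Delta^w$-interval containing $T$.

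The variable $Z_0$ records each $y_k(x,t_v)$ with $k\ge i+2$ to the extra precision $\Delta$. So, with $a=a(v,u)$, formula \eqref{taylor} gives
$$2^{-\lfloor a_i\ell\rfloor}y_i(x,t_{v+h})=z_1+cTz_2+\omega(Z_0,T)+O(\Delta)$$
for some function $\omega$ and a deterministic $c\sim1$. Thus, given $Z_0$, each value of $Z[1;1,0]$ confines $z$ to an $O(\Delta)$-tube with direction $(-cT,1)$.

Let $\zeta\to0$ sufficiently slowly. Discard the following:
\begin{itemize}
\item the values of $Z_0$ with probability less than $\Delta^{H_0+\zeta}$;
\item the values of $Z[0;1,1]$ with probability less than $\Delta^{H_0+\mu_1+\mu_2+\zeta}$;
\item the values of $Z_0$ that occur with more than $\Delta^{-\sigma-\mu_1-\zeta}$ values of $Z[1;1,0]$.
\end{itemize}
The first two kinds have total probability $\Delta^{\zeta-o(1)}$, by the bounds on the numbers of values. Since $Z[1;1,0]$ determines $Z_0$ up to $O(1)$ possibilities, there are at most $\Delta^{-H_0+\zeta-o(1)}$ values of the third kind, and these also have total probability at most $\Delta^{\zeta-o(1)}$. We can therefore condition on a surviving value of $Z_0$ for which the surviving $\Delta$-squares have conditional probability at least $1/2$.

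Now each $\Delta^r$-square has probability at most $\Delta^{(\mu_1+\mu_2)r-o(1)}$. Given a surviving $\Delta$-square, each $\Delta^w$-interval of values of $T$ has probability at most $\Delta^{\sigma w-o(1)}$. Pigeonhole the dyadic sizes of the probabilities of the squares, and of the directions through each square. This produces a $(\Delta,\mu_1+\mu_2,\Delta^{-o(1)})$-set of squares, with a $(\Delta,\sigma,\Delta^{-o(1)})$-set of tubes through each. The total number of tubes is at most $\Delta^{-\sigma-\mu_1-o(1)}$. After a bounded linear change of variables, Theorem \ref{rw} applies and gives
$$\sigma+\mu_1\ge\min\Big\{\sigma+\mu_1+\mu_2,\ \frac{3\sigma+\mu_1+\mu_2}2,\ \sigma+1\Big\}.$$
The first and third terms exceed the left side. Hence $\mu_1\ge\sigma+\mu_2$, that is, $d_{i+1}\ge d_i+\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}(c)]
At almost every point of $\cT$, Lemma \ref{linear} applies, $\phi$ is differentiable, and both partial derivatives of $g$ exist. At such a point
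$$\partial_u\phi=\sum_id_i,\qquad\partial_v\phi=\sigma+\sum_i(i-1)d_i .$$
By (a), \eqref{gv} and \eqref{gu}, we have $0\le\tau\le\sigma\le s$ and $\kappa\le d_1$. If $\kappa>0$ and $\tau>0$, then Lemma \ref{chain} and induction on $i$ give $d_i\ge m_i(\kappa,\tau)$.
\end{proof}

This finishes the proof of Theorem \ref{main}.

\section{The proof of Theorem \ref{sharp}}

Let $p>p_0=p_n(s)$. In this section $K=2^k$ and $N$ are free parameters, $\delta=K^{-N}$ and $M=2^{\lfloor sk\rfloor}$. Put
$$\Theta_m=\Big\{\sum_{j=1}^mc_jK^{-j}:\ c_j\in\{0,\dots,M-1\}\Big\}.$$
The intervals $[t,t+K^{-m})$ with $t\in\Theta_m$ form an $(s,K^2)$-regular family. Multiscale arithmetic examples of a related kind were used for planar projections by Orponen and Ren \cite{ORen}; see also \cite{ORoy}.

\subsection{The example for general $s$}

We fix a large $N$ and let $K\to\infty$. Implicit constants may depend on $N$, but exponents written $O(1)$ do not. Put $\delta_1=\delta^n$ and $L=n^2N$. For a small $c=c(n,N)>0$ let
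$$B_i=\max\{1,\lfloor cK/M^i\rfloor\}\sim K^{1-sw_i}.$$
Let $Y$ be the set of $x\in\mathbb Z^n$ such that each $x_i$ has the form $\sum_{0\le l<L}b_lK^l$ with integers $0\le b_l<B_i$. Thus $x_i=0$ when $B_i=1$. Consider
$$f(x)=\sum_{t\in\Theta_{nN}}e^{2\pi i\gamma(t)\cdot x}.$$

Let $x\in Y$ and $t\in\Theta_m$ with $m\le nN$. Multiplying out without carrying, $x_jt^r$ is a Laurent polynomial in $K$ of degree less than $L$. Its coefficients are nonnegative integers of size at most $C_{n,N}\,cK/M^{j-r}$.

Taking $r=j$, we see that $\gamma(t)\cdot x$ is within $C'_{n,N}c$ of an integer. So, for $c$ small,
\begin{equation}\label{peak}
|f|\gtrsim\delta_1^{-s}\quad\text{on the $c$-neighborhood of }Y .
\end{equation}
Taking $r=j-i$, we see that the coefficients of $y_i(x,t)$ are $O(B_i)$. So for each integer $0\le a\le L$, the set $y_i(Y,t)$ meets $O(B_i^{L-a})$ dyadic intervals of length $K^a$.

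Let $X$ be the union of the lattice cubes $Q$ of side $\delta_1^{-1}$ that meet the $c$-neighborhood of $Y$. We apply Theorem \ref{main} at scale $\delta_1$, with exponent $p_0$, with $R=n+1$, and with a small $\zeta$ in place of $\eps$. This is allowed if $N$ is large in terms of $\zeta$. Suppose that $I$ is active and $|I|=\delta_1^v$ is a power of $K$. By the count above, the boxes in $\cU_I$ that meet $X$ have total volume
$$\lesssim|Y|\prod_i\delta_1^{-sw_i(1+(i-1)v)} .$$
The other dyadic lengths cost a factor $K^{O(1)}$. Hence, for any unimodular coefficients $\omega_t$,
$$\int_X\Big|\sum_{t\in\Theta_{nN}}\omega_te^{2\pi i\gamma(t)\cdot x}\Big|^{p_0}dx\lesssim K^{O(1)}\delta_1^{-\zeta}|Y|\max_{0\le v\le1}\delta_1^{-sE(v)},$$
where
$$E(v)=v+(1-v)\frac{p_0}2+\sum_iw_i(1+(i-1)v).$$
The function $E$ is affine and $E(1)=p_0$. Also $E(0)\le p_0$, because $2\sum_iw_i\le1+\sum_iiw_i$. So the maximum is $\delta_1^{-sp_0}$. As the $\omega_t$ are arbitrary, the same bound holds on every translate of $X$.

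Now group the frequencies into intervals $I$ of length $\delta$, and put $Sf=(\sum_{|I|=\delta}|f_I|^2)^{1/2}$. By Khintchine's inequality, $Sf$ obeys the same $L^{p_0}$ bound. We also have $Sf\lesssim\delta^{s/2}\delta_1^{-s}$ everywhere. The function $\sum_{Q\subset X}|\psi_Q|^p$ is dominated by a summable combination of indicators of translates of $X$. Therefore
$$\sum_{Q\subset X}\|\psi_QSf\|_p^p\lesssim K^{O(1)}\delta_1^{-\zeta}\,\delta^{s(p-p_0)/2}\,|Y|\,\delta_1^{-sp}.$$
On the other hand, \eqref{peak} gives $\sum_{Q\subset X}\|\psi_Qf\|_p^p\gtrsim|Y|\delta_1^{-sp}$. So for some $Q$,
$$\|\psi_Qf\|_p^p\gtrsim\delta^{-s(p-p_0)/2+n\zeta+O(1/N)}\|\psi_QSf\|_p^p .$$
The functions $\psi_Qf_I$ are Schwartz and have Fourier support in $\theta_I$, and the intervals $I$ form an $(s,\delta^{-2/N})$-regular family. Taking $\zeta$ small and then $N$ large proves the first assertion of Theorem \ref{sharp}, with $\eps=s(p-p_0)/(4p)$.

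\subsection{Bounded regularity constants when $s\ge1/2$}

Here we fix a large $K$ and let $N\to\infty$. Implicit constants may depend on $K$. Let $\cJ$ correspond to $\Theta_N$, and put
$$f_J(x)=e^{2\pi i\gamma(t_J)\cdot x}\,\psi\big(\delta y_1(x,t_J),\dots,\delta^ny_n(x,t_J)\big).$$
For $0\le x_1\le\delta^{-1}$,
$$|f(x_1,0,\dots,0)|\ge\prod_{j=1}^N\Big|\sum_{0\le c<M}e^{2\pi icx_1K^{-j}}\Big|.$$
Each factor is at least $M/2$ if $x_1$ is an integer whose base $K$ digits are less than $\max\{1,\lfloor K/(20M)\rfloor\}$. Counting these integers and using the Plancherel--P\'olya inequality, we get
\begin{equation}\label{lower}
\|f\|_p^p\gtrsim\delta^{-(1-s)-sp+O(1/\log K)}.
\end{equation}

Let $T_J=\{x:|y_i(x,t_J)|\le\delta^{-i}\text{ for all }i\}$ and $\mu=\sum_J\mathbf 1_{T_J}$. For fixed $x$, the set $\{t:|y_1(x,t)|\le\delta^{-1}\}$ consists of at most $n$ intervals. If $r\ge\delta$ is dyadic and $\mu(x)>2nK^2(r/\delta)^s$, then one of these intervals contains an active interval $I$ of length $r$. Markov's inequality for the polynomial $y_1(x,\cdot)$ then gives $|y_i(x,t_I)|\lesssim\delta^{-1}r^{1-i}$. So the set of such $x$ has measure $\lesssim r^{-s}\delta^{-n}r^{-n(n-1)/2}$. Since $s(p_0/2-1)\le n(n-1)/2$, summing over $r$ yields
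$$\int\mu^{p_0/2}\lesssim\log(1/\delta)\,\delta^{-s-n(n+1)/2}.$$
The tails of $\psi$ are handled by dilating all the $T_J$ about the origin. Using also $Sf\lesssim\delta^{-s/2}$, we find
$$\|Sf\|_p^p\lesssim\log(1/\delta)\,\delta^{-s-n(n+1)/2-s(p-p_0)/2}.$$
For $s\ge1/2$ we have $1-s+sp_0=s+n(n+1)/2$. Comparing with \eqref{lower}, and taking $K$ large, we see that \eqref{sqeq} fails with $\eps=s(p-p_0)/(4p)$ and $\Lambda=K^2$. \qed

\end{document}
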